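\documentclass[12pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The Global Bifurcation Diagram of the 1D Linearized Nonlinear Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the linearization of the one-dimensional focusing Nonlinear Schr\"odinger Equation about its soliton, for every power $p>1$. Coles and Gustafson showed that an eigenvalue leaves the edge of the essential spectrum as $p$ moves away from $3$. We follow this eigenvalue, and all the others, over the whole range of $p$. Edge resonances occur exactly along a sequence $3=p_1>p_2>\cdots\to1$, which we locate. Each gives rise to one branch of simple eigenvalues, analytic and strictly monotone in $p$ (at $p=3$, one branch on each side), and there are no other nonzero eigenvalues. The bifurcation at $p=3$ is the only degenerate one, and we find its leading coefficient in closed form. No step of the proof is numerical.
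\end{abstract}

\section{Introduction}

The focusing Nonlinear Schr\"odinger Equation on the line,
\[
 i\partial_t\psi=-\partial_x^2\psi-|\psi|^{p-1}\psi, \qquad\qquad (\mathrm{NLS}_p)
\]
has an explicit soliton $Q_p(x)e^{it}$ for each $p>1$. The behaviour of nearby solutions depends on the spectrum of the \emph{linearized operator} $\cL_p$, which we normalize to have essential spectrum $(-\infty,-1]\cup[1,\infty)$. Two features matter most: eigenvalues in the gap, called \emph{internal modes}, and \emph{resonances} at the edges $\pm1$.

Our starting point is the theorem of Coles and Gustafson \cite{CG}. The operator $\cL_3$ has edge resonances, and they proved that for small $p-3\neq0$ there is an eigenvalue $1-\alpha^2$ with $\alpha=\alpha_2(p-3)^2+O(|p-3|^3)$. The positivity of $\alpha_2$ was checked numerically. The computations of Chang, Gustafson, Nakanishi and Tsai \cite{CGNT} suggest that this is one piece of a global diagram, in which further eigenvalues enter the gap as $p$ decreases and all of them move monotonically. We prove that diagram in full. In informal terms:
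\bigskip

{\it\noindent
$\cL_p$ has edge resonances exactly at a sequence of powers $3=p_1>p_2>\cdots$, with $2/(p_k-1)=k+\frac12+O(1/k)$. As $p$ decreases from $p_k$ to $1$, one simple eigenvalue travels monotonically from the edge to $0$. As $p$ increases from $3$, one eigenvalue travels monotonically from the edge to $0$, arrives at $p=5$, and continues along the imaginary axis. Up to sign there are no other nonzero eigenvalues. The distance to the edge is of order $(p-3)^4$ near $p_1$, and of order $(p-p_k)^2$ near every other $p_k$.}
\bigskip

\noindent
Theorem~\ref{main} in Section~\ref{secmain} is the precise version. It also contains two-sided bounds for every internal mode, and the value
\[
 \alpha_2=\frac1{4\sqrt2}\Big(\sum_{n\ge0}\frac1{(n+2^{-1/2})^2}-1\Big)=0.3162\ldots
\]

Several parts of the picture were known. In \cite{CGNT} the eigenvalues are shown to interlace with those of two scalar operators. This confines each of them to an interval, but does not decide when a new one emerges from the edge. The existence of exactly one internal mode for $2<p<5$, $p\ne3$, is deduced from \cite{CGNT} in \cite[Proposition 1.2]{CM2}. Cuccagna and Maeda \cite[Lemma 11.3]{CM1}, following Martel \cite{Martel}, reproved the theorem of \cite{CG} and expressed $\alpha_2$ through a positive integral; see also Rialland \cite{Rialland}. Embedded eigenvalues were excluded for $p\ge5$ in \cite{Perelman,KS}, and more generally by Collot, Germain and Pacherie \cite{CGP} and by Kim \cite{Kim}. Edge resonances are absent for $p>5$ \cite{KS}, and the set of resonant powers is discrete \cite[Proposition 1.3]{CM2}.

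What remained open, to our knowledge, is the determination of that set, the exact number of eigenvalues for $p<2$, the nature of the later bifurcations, and monotonicity in $p$. These questions matter for asymptotic stability. The theorems of \cite{CM2,CM3} take the numerical picture of \cite{CGNT}, including monotonicity in \cite{CM2}, as a hypothesis, and they exclude the unknown resonant powers. Our result verifies those spectral hypotheses (Remark~\ref{remCM}).

We use the factorization identity of \cite{CGNT} to pass to a transformed system, as was done near the cubic case in \cite{Martel,CM1,Rialland}. Here the system is treated without perturbation theory. In a space weighted by $\sech^2$ it becomes a self-adjoint problem with compact resolvent, even at the edge, and its diagonal part has explicit spectrum. The main step is a virial identity which shows that the eigenvalues of this problem cross zero transversally, and in a known direction, as $p$ varies.

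Section~\ref{secsetup} sets up and transforms the problem. Section~\ref{prelim} counts and encloses the eigenvalues. The main theorem is stated and proved in Section~\ref{secmain}, and Section~\ref{secconst} evaluates the constants.

\section{Mathematical Setup}\label{secsetup}

The soliton profile is given by $Q_p^{p-1}(x)=\frac{p+1}2\sech^2(\frac{p-1}2x)$. Substituting $\psi=(Q_p+h)e^{it}$ and keeping the linear terms gives $i\partial_t\vec h=\cL_p\vec h$ for $\vec h=(h,\bar h)^T$, where, as in \cite{CG},
\[
 \cL_p=\sigma_3H,\qquad \sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
 H=-\partial_x^2+1-\frac12\begin{pmatrix}p+1&p-1\\p-1&p+1\end{pmatrix}Q_p^{p-1}.
\]
This operator acts on $L^2(\R,\C^2)$ with domain $H^2$. Outside $(-\infty,-1]\cup[1,\infty)$ its spectrum consists of isolated eigenvalues. Conjugation by $\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ changes $\cL_p$ to $-\cL_p$. The eigenvalue $0$ is completely described in \cite{Wein}, so we study
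\begin{equation}\label{spec}
 \cL_pu=zu,\qquad z\in\C\setminus\{0\}.
\end{equation}
A \emph{resonance function} is a bounded solution with $z=\pm1$ that is not in $L^2$.

Throughout we write
\[
 s=\frac2{p-1},\qquad d=|s-1|=\frac{|p-3|}{p-1},\qquad y=\frac xs,\qquad S=\sech^2y,\qquad T=\tanh y.
\]
Thus $s$ decreases with $p$, and $p=2,3,5$ correspond to $s=2,1,\frac12$. Primes on functions of $y$ denote $\partial_y$, and $\langle\cdot,\cdot\rangle$ is the pairing of $L^2(dy)$. Let
\[
 A_\nu=-\partial_y^2+s^2-\nu(\nu+1)S=A_{-1-\nu}.
\]
For $\nu\ge0$ the bottom of the spectrum of $A_\nu$ is $s^2-\nu^2$, with ground state $\sech^\nu y$ if $\nu>0$. In terms of $u_\pm=u_1\pm u_2$, problem \eqref{spec} reads
\begin{equation}\label{pm}
 A_{s+1}u_+=s^2z\,u_-,\qquad A_su_-=s^2z\,u_+ .
\end{equation}
The following reduction is due to \cite[Section 3]{CGNT}. We include the proof because we need it for bounded solutions as well.

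\begin{lemma}\label{darboux}
For $z\ne0$ there is a linear bijection between the solutions of \eqref{spec} and those of
\begin{equation}\label{ab}
 A_da=s^2z\,b,\qquad A_{d-1}b=s^2z\,a .
\end{equation}
In both directions it is a differential operator with bounded coefficients, and it preserves parity, boundedness and square integrability.
\end{lemma}

\begin{proof}
Let $D=\partial_y+sT$ and $D^*=-\partial_y+sT$. With $h_0=-\partial_y^2+s^2T^2$ we have $D^*D=A_s=h_0-sS$ and $DD^*=A_{s-1}=h_0+sS$. Also $A_{s+1}=D^*D-2(s+1)S$ and $A_{s-2}=DD^*+2(s-1)S$. Hence
\[
 DA_{s+1}D^*-D^*A_{s-2}D=2s(h_0S+Sh_0)-\big[2(s+1)DSD^*+2(s-1)D^*SD\big].
\]
Since $S'=-2TS$, the first term and the bracket both equal $4s(-\partial_yS\partial_y+s^2T^2S)-2sS''$. So $DA_{s+1}D^*=D^*A_{s-2}D$, and it follows that
\[
 D^2A_{s+1}A_s=A_{s-1}A_{s-2}D^2,\qquad A_{s+1}(D^*)^2A_{s-2}\,D^2=(A_{s+1}A_s)^2 .
\]
Put $\mu=s^4z^2$. Then $D^2$ maps the solutions of $A_{s+1}A_sv=\mu v$ injectively into those of $A_{s-1}A_{s-2}w=\mu w$. Both spaces have dimension four, so this map is a bijection, with inverse $\mu^{-2}A_{s+1}(D^*)^2A_{s-2}$.

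The first equation is equivalent to \eqref{pm}, with $v=u_-$. The second is equivalent to \eqref{ab}, because $(A_{s-1},A_{s-2})$ equals $(A_d,A_{d-1})$ if $s\ge1$ and $(A_{d-1},A_d)$ if $s<1$. Finally, a solution of \eqref{pm} or \eqref{ab} that lies in $L^\infty$ or $L^2$ has all its derivatives in the same space.
\end{proof}

For real $z>0$ we rotate to $\Psi=(f,g)^T=2^{-1/2}(a+b,a-b)^T$. Then \eqref{ab} becomes
\begin{equation}\label{fg}
 -\Psi''+K\Psi=SM\Psi,\qquad K=\begin{pmatrix}\kappa^2&0\\0&\ell^2\end{pmatrix},\qquad M=\begin{pmatrix}d^2&d\\d&d^2\end{pmatrix},
\end{equation}
where
\[
 \kappa^2=s^2(1-z),\qquad \ell=s\sqrt{1+z}.
\]
We take $\kappa\ge0$ when $z\le1$, and we work with real-valued solutions. We shall also use the notation $\beta_n(m)=(m+n)(m+n+1)$ and the identity
\begin{equation}\label{ladder}
 (-\partial_y^2+m^2)\,T^\iota\sech^my=\beta_\iota(m)\,S\,T^\iota\sech^my,\qquad \iota\in\{0,1\}.
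\end{equation}

\section{Some Preliminaries}\label{prelim}

We first exclude eigenvalues in the essential spectrum. As explained in the introduction, this is not a new result. We need the endpoint $z=1$, and a short argument covers all $z\ge1$ at once.

\begin{lemma}\label{embedded}
For $z\ge1$, the system \eqref{fg} has no nonzero solution in $L^2$.
\end{lemma}

\begin{proof}
Suppose $\Psi$ is one. We may assume that it has parity $(-1)^\iota$, with $\iota\in\{0,1\}$. Since $S$ decays exponentially, \eqref{fg} has a basis of solutions asymptotic at $+\infty$ to those of $\Psi''=K\Psi$. As $\kappa^2\le0$, the solutions in $L^2(0,\infty)$ form a one-dimensional space.

Put $m_j=\ell+2j$, and define vectors $v_j$ by
\[
 v_0=(0,1)^T,\qquad (m_{j+1}^2-K)v_{j+1}=(\beta_\iota(m_j)-M)v_j .
\]
The matrices on the left are invertible, and $v_{j+1}=(I+o(1))v_j$. So $\Phi(\tau)=\sum v_j\tau^j$ is either a polynomial or has radius of convergence exactly $1$. By \eqref{ladder}, $T^\iota\sech^\ell(y)\Phi(S)$ solves \eqref{fg} on $y>0$. It decays, so we may assume that it equals $\Psi$.

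Now $\Phi$ solves a linear differential equation whose only finite singular points are $\tau=0$ and $\tau=1$. The function $\Psi/(T^\iota\sech^\ell y)$ is even and analytic near $y=0$, hence analytic in $T^2=1-S$. Thus $\Phi$ is regular at $\tau=1$ as well, and must be a polynomial.

Its last nonzero coefficient $v_j$ is an eigenvector of $M$ with eigenvalue $\beta_\iota(m_j)$. The eigenvalues of $M$ are $d(d\pm1)$, so $m_j+\iota\in\{d,d-1\}$. If $s\ge1$ this contradicts $m_j>s>d$. If $s<1$, then $0<d<1$, which forces $j=0$. But $v_0$ is not an eigenvector of $M$ when $d\neq0$.
\end{proof}

Consider a bounded solution at $z=1$. It has $f''=O(S)$, and $g$ is the convolution of $e^{-\ell|y|}$ with a function that is $O(S)$. Therefore, for every $\eta<\min(2,\sqrt2s)$,
\begin{equation}\label{decay}
 f-f(\pm\infty),\ f'=O(S),\qquad g,\ g'=O(e^{-\eta|y|})\qquad(y\to\pm\infty).
\end{equation}

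We next introduce two self-adjoint problems. The operator $P=A_{d-1}$ is bounded below by $s^2-\max(d-1,0)^2>0$. Give $H^{-1}$ the inner product $\langle a,P^{-1}\tilde a\rangle$. In this space $PA_d$, with domain $H^3$, is the self-adjoint operator of the form $\langle a,A_da\rangle$. It is a relatively compact perturbation of $(-\partial_y^2+s^2)^2$. Hence $s^{-4}PA_d$ has essential spectrum $[1,\infty)$, and we list its eigenvalues below $1$, with multiplicity, as
\[
 \zeta_1\le\zeta_2\le\cdots<1 .
\]
By Lemmas~\ref{darboux} and~\ref{embedded}, $z\ne0$ is an eigenvalue of $\cL_p$ if and only if $z^2$ is one of the $\zeta_k$, and the eigenspaces have the same dimension and parity. The bottom of the spectrum of $A_d$ is $s^2-d^2=2s-1$. Consequently, for $p\ne3$ and whenever $\zeta_1$ exists,
\begin{equation}\label{sign}
 \sgn\zeta_1=\sgn(5-p).
\end{equation}

The second problem lives in $L^2_S=L^2(\R,S\,dy)$. For $\kappa\ge0$ let $B(\kappa)$ be the self-adjoint operator in $L^2_S$ of the form $\int(\phi'^2+\kappa^2\phi^2)\,dy$. The form domain is $X_\kappa=H^1$ if $\kappa>0$, and $X_0=\{\phi:\phi'\in L^2\}$. It embeds compactly in $L^2_S$ and contains $C_c^\infty$ densely. In the variable $T\in(-1,1)$, $B(\kappa)$ is the associated Legendre operator. Its eigenvalues and eigenfunctions are
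\[
 \beta_n(\kappa)=(\kappa+n)(\kappa+n+1),\qquad \sech^\kappa(y)\,C_n^{(\kappa+1/2)}(T),\qquad n=0,1,2,\dots,
\]
where $C_n^{(\kappa+1/2)}$ is the Gegenbauer polynomial, of parity $(-1)^n$. For $0<z\le1$ define, on $X_\kappa\times H^1$,
\[
 q_{s,z}[\Psi]=\int\big(|\Psi'|^2+K\Psi\cdot\Psi-SM\Psi\cdot\Psi\big)\,dy .
\]
This is the form of the following operator on $L^2_S\times L^2_S$, which has compact resolvent:
\[
 \cB(s,z)=\begin{pmatrix}B(\kappa)-d^2&-d\\-d&B(\ell)-d^2\end{pmatrix}.
\]
Let $N(s,z)$ be the number of its negative eigenvalues.

\begin{lemma}\label{count}
The kernel of $\cB(s,z)$ consists of the $L^2$ solutions of \eqref{fg} if $0<z<1$, and of the bounded solutions if $z=1$. In both cases
\[
 N(s,z)=\#\{k:\zeta_k<z^2\}.
\]
The same count holds within each parity class.
\end{lemma}

\begin{proof}
The kernel consists of the solutions in the form domain, which settles the first claim for $z<1$. For $z=1$, bounded solutions lie in $X_0\times H^1$ by \eqref{decay}. Conversely, a solution in $X_0\times H^1$ has $f'\in L^2$ and $f''=O((1+|y|)^{1/2}S)$. So $f'$ decays exponentially and $\Psi$ is bounded.

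By density, $N(s,z)$ is the maximal dimension of a subspace of $H^1\times H^1$ on which $q_{s,z}$ is negative definite. On that space
\begin{align*}
 q_{s,z}[\Psi]&=\langle a,A_da\rangle+\langle b,Pb\rangle-2s^2z\langle a,b\rangle\\
 &=\langle a,A_da\rangle-s^4z^2\langle a,P^{-1}a\rangle+\|P^{1/2}(b-s^2zP^{-1}a)\|_{L^2}^2 .
\end{align*}
The count follows from the min-max principle for $PA_d$.
\end{proof}

At $p=3$ we have $M=0$. So there are no nonzero eigenvalues, and the bounded solutions at $z=1$ are the multiples of $(1,0)^T$. The rest of the range $p\ge2$ is covered by the next lemma.

\begin{lemma}\label{large}
If $s\ne1$, then $N(s,1)\ge1$. If $0<d\le1$, that is, if $p\ge2$ and $p\ne3$, then $N(s,1)=1$, $\ker\cB(s,1)=\{0\}$, and the eigenfunction of $\zeta_1$ is even.
\end{lemma}

\begin{proof}
The even function $\Psi=(1,0)^T$ gives $q_{s,1}[\Psi]=-2d^2<0$. Now let $0<d\le1$, and write
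\[
 q_{s,1}[\Psi]=\int\big(a'^2-d(d+1)Sa^2\big)+\int\big(b'^2+d(1-d)Sb^2\big)+2s^2\int g^2 .
\]
If $\int Sa=0$, the first integral is nonnegative, because $\beta_1(0)=2\ge d(d+1)$. The sum can then vanish only if $g=0$ and $b$ is constant. In that case $a=b$ is a constant with $\int Sa=0$, so $\Psi=0$. Thus $q_{s,1}$ is positive definite on a hyperplane, and the second eigenvalue of $\cB(s,1)$ is positive.
\end{proof}

\begin{lemma}\label{enclose}
Let $s>\frac12$, $s\ne1$, $0<z\le1$, and suppose $\ker\cB(s,z)\ne\{0\}$. Put $n=N(s,z)$, and let $\iota\in\{0,1\}$ have the parity of $n$. Then the kernel is one-dimensional, its elements have parity $(-1)^n$, and
\begin{equation}\label{encl}
 d^2<\beta_n(\kappa)\le d^2+\frac{d^2}{\beta_\iota(\ell)-d^2},\qquad\qquad d-1<\kappa+n<d .
\end{equation}
\end{lemma}

\begin{proof}
Since $\ell>s>d$, we have $\beta_0(\ell)-d^2>d$. So $R=(B(\ell)-d^2)^{-1}$ is positive and injective, and
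\[
 d^2\|R\|=\rho:=\frac{d^2}{\beta_0(\ell)-d^2}<d .
\]
Completing the square in $g$ shows that $\cB(s,z)$ has the same nullity and the same number of negative eigenvalues as
\[
 G=B(\kappa)-d^2-d^2R .
\]
The kernels correspond under $g=dRf$. By min-max, the eigenvalues $\gamma_0\le\gamma_1\le\cdots$ of $G$ satisfy
\[
 \beta_j(\kappa)-d^2-\rho\le\gamma_j<\beta_j(\kappa)-d^2 .
\]
If $\gamma_j=0$, then $d^2<\beta_j(\kappa)\le d^2+\rho<d(d+1)$, which implies $d-1<\kappa+j<d$. At most one integer $j$ has this property. So the kernel is one-dimensional and $j=n$.

Now repeat the argument within the parity class $(-1)^{\iota'}$ that contains the kernel. There the eigenvalues of $B(\kappa)$ are the $\beta_j(\kappa)$ with $j\equiv\iota'\pmod 2$, and $\beta_0(\ell)$ may be replaced by $\beta_{\iota'}(\ell)$. The uniqueness of $j$ gives $\iota'=\iota$, and \eqref{encl} follows.
\end{proof}

\section{Global Bifurcation Analysis}\label{secmain}

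We can now state the main result. Let $\psi_1(r)=\sum_{n\ge0}(n+r)^{-2}$ be the trigamma function.

\begin{theorem}\label{main}
There are powers $3=p_1>2>p_2>p_3>\cdots>1$, satisfying
\begin{equation}\label{pk}
 k(k-1)-1<\Big(\frac{3-p_k}{p_k-1}\Big)^2<k(k-1)\qquad(k\ge2),
\end{equation}
for which the following hold.
\begin{enumerate}
\item[(i)] \emph{Resonances.} For $p>1$, the points $\pm1$ are resonances of $\cL_p$ if and only if $p=p_k$ for some $k$. The resonance function at each edge is then unique up to a factor and has parity $(-1)^{k-1}$. There are never eigenvalues in $(-\infty,-1]\cup[1,\infty)$.

\item[(ii)] \emph{Eigenvalues.} The nonzero eigenvalues of $\cL_p$ are exactly:
\begin{itemize}
\item for $1<p<3$, one pair $\pm z_k(p)$ for each $k$ with $p<p_k$, where $0<z_1<z_2<\cdots<1$;
\item for $3<p<5$, one pair $\pm z_1(p)$ with $0<z_1<1$;
\item for $p>5$, one purely imaginary pair $\pm z_1(p)$.
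\end{itemize}
There are none for $p=3$ or $p=5$. Each is algebraically simple, and the eigenfunction of $z_k$ has parity $(-1)^{k-1}$.

\item[(iii)] \emph{Monotonicity.} Each $z_k$ is real analytic on $(1,p_k)$, has $dz_k/dp>0$ there, and maps this interval onto $(0,1)$. With $z_1(5)=0$, the function $z_1^2$ is real analytic on $(3,\infty)$ and has strictly negative derivative there.

\item[(iv)] \emph{Edge bifurcations.} Near $p_k$ we have $z_k=1-(\alpha^{(k)})^2$ wherever $z_k$ is defined, with $\alpha^{(k)}$ real analytic in a full neighbourhood of $p_k$. For $k\ge2$,
\[
 \alpha^{(k)}(p)=c_k(p_k-p)+O\big((p-p_k)^2\big),\qquad c_k>0,
\]
whereas
\begin{equation}\label{cubic}
 \alpha^{(1)}(p)=\frac{2r^2\psi_1(r)-1}{4\sqrt2}\,(p-3)^2+O\big((p-3)^4\big),\qquad r=\frac{\sqrt2}{p-1}.
\end{equation}
As $p\to p_k$, the suitably normalized eigenfunction converges locally uniformly to the resonance function.

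\item[(v)] \emph{Location.} For $1<p<5$, every $z=z_k(p)$ satisfies \eqref{encl} with $n=k-1$.
\end{enumerate}
\end{theorem}

\begin{remark}\rm
Formula \eqref{cubic} gives both the quadratic and the cubic Taylor coefficient of the function $\alpha$ of \cite{CG}, and shows that its Taylor series converges. In particular $\alpha_2=(\psi_1(2^{-1/2})-1)/(4\sqrt2)$, which is positive because $\psi_1(r)>r^{-2}$. The bounds \eqref{pk} imply $2/(p_k-1)=k+\frac12+O(1/k)$.
\end{remark}

\begin{remark}\label{remCM}\rm
Part (iii) proves Assumption 1.4 of \cite{CM2}, that $dz_1/dp<0$ on $(3,5)$. The theorem also proves items 1--5 of Statement 1.2 in \cite{CM3}, whose power $p_0$ is our $p_2\in(1.828,1.84)$; see Section~\ref{secconst}. By part (i), the non-resonance condition of both papers holds for every $p>p_2$ other than $3$. The remaining hypothesis in their stability theorems is the nonlinear Fermi golden rule, which we do not address.
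\end{remark}

The proof rests on the following transversality property. The derivative $\partial_sq_{s,z}$ is taken with $z$ and $\Psi$ fixed.

\begin{lemma}\label{trans}
Let $s>\frac12$, $s\ne1$, $0<z\le1$, and $0\ne\Psi\in\ker\cB(s,z)$. Then
\[
 \partial_sq_{s,z}[\Psi]<0\quad\text{if } s>1,\qquad\qquad \partial_sq_{s,z}[\Psi]>0\quad\text{if } s<1 .
\]
\end{lemma}

\begin{proof}
First we show that $fg\ge0$ when $d\le1$. In that case Lemmas~\ref{count} and~\ref{large} give $z^2=\zeta_1$ and $N(s,z)=0$, so $q_{s,z}\ge0$. Therefore
\[
 0\le q_{s,z}[(|f|,|g|)^T]=q_{s,z}[\Psi]-2d\int S(|fg|-fg)=-2d\int S(|fg|-fg),
\]
and the claim follows.

Direct differentiation gives
\begin{equation}\label{dq}
 \partial_sq_{s,z}[\Psi]=\frac2s\int K\Psi\cdot\Psi-\sgn(s-1)\int S\big(2d|\Psi|^2+2fg\big).
\end{equation}
If $s<1$, then $d<1$ and $fg\ge0$, so this is positive.

If $s>1$, the two terms in \eqref{dq} compete, and we eliminate the first one. Multiply \eqref{fg} by $\Psi$, then by $2y\Psi'$, and integrate. There are no boundary terms, since $\Psi'$ and $K\Psi$ decay exponentially; for $z=1$ this is \eqref{decay}. We obtain
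\[
 \int|\Psi'|^2+\int K\Psi\cdot\Psi=\int SM\Psi\cdot\Psi,\qquad
 \int|\Psi'|^2-\int K\Psi\cdot\Psi=-\int(yS)'M\Psi\cdot\Psi .
\]
Subtraction yields $\int K\Psi\cdot\Psi=\int S(1-yT)M\Psi\cdot\Psi$. Inserting this in \eqref{dq}, with $s=d+1$, we find
\begin{equation}\label{virial}
 -s\,\partial_sq_{s,z}[\Psi]=\int S\big[2d|\Psi|^2+2(1-d)fg\big]+2\int yTS\big[d^2|\Psi|^2+2dfg\big].
\end{equation}
Note that $yT\ge0$. If $d\le1$, then $fg\ge0$, and the two brackets are at least $2d|\Psi|^2$ and $d^2|\Psi|^2$. If $d>1$, then $2|fg|\le|\Psi|^2$ shows that they are at least $(d+1)|\Psi|^2$ and $d(d-1)|\Psi|^2$. In both cases \eqref{virial} is positive.
\end{proof}

\begin{lemma}\label{thresholds}
There are numbers $1=s_1<2<s_2<s_3<\cdots$ such that $\ker\cB(s,1)\ne\{0\}$ exactly when $s$ is one of the $s_k$, and
\[
 N(s,1)=\#\{k:s_k<s\}\qquad(s\ge1).
\]
Moreover $k(k-1)-1<(s_k-1)^2<k(k-1)$ for $k\ge2$.
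\end{lemma}

\begin{proof}
The range $s\le2$ was settled in Section~\ref{prelim}. For $s>1$ the forms $q_{s,1}$ have the fixed domain $X_0\times H^1$ and depend polynomially on $s$. So the eigenvalues $\theta_1(s)\le\theta_2(s)\le\cdots$ of $\cB(s,1)$ are continuous, and they are analytic where they are simple \cite[Chapter VII]{Kato}. By Lemma~\ref{large}, $\theta_1<0$.

Fix $k\ge2$. The same lemma gives $\theta_k(s)>0$ for $1<s\le2$. Testing with $g=0$ and $f$ in the span of the first $k$ eigenfunctions of $B(0)$ gives $\theta_k(s)<0$ when $d^2>k(k-1)$. At any zero, $\theta_k$ is simple by Lemma~\ref{enclose}. Hence, by Lemma~\ref{trans},
\[
 \frac{d\theta_k}{ds}=\frac{\partial_sq_{s,1}[\Psi]}{\int S|\Psi|^2}<0
\]
there. It follows that $\theta_k$ has exactly one zero $s_k>2$, and is negative precisely for $s>s_k$. Simplicity gives $\theta_{k+1}(s_k)>0$, so $s_{k+1}>s_k$.

Finally, apply \eqref{encl} at $s_k$, with $\kappa=0$, $n=k-1$ and $\ell=\sqrt2s_k$. Since $\beta_\iota(\ell)>2d^2$, it gives $d^2<k(k-1)<d^2+1$.
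\end{proof}

By Lemmas~\ref{count}, \ref{large} and~\ref{thresholds}, $\zeta_1$ exists exactly for $s\ne1$, and for $k\ge2$, $\zeta_k$ exists exactly for $s>s_k$. All the $\zeta_k$ are simple, by Lemma~\ref{large} for $s\le2$ and by Lemma~\ref{enclose} for $s>2$.

\begin{lemma}\label{mono}
The function $\zeta_k$ is real analytic on its domain. It satisfies $d\zeta_k/ds<0$ on $(s_k,\infty)$, and $d\zeta_1/ds>0$ on $(0,1)$.
\end{lemma}

\begin{proof}
On each side of $s=1$, the operators $s^{-4}PA_d:H^3\to H^{-1}$ depend analytically on $s$. The $\zeta_k$ are continuous by min-max, and they are simple and isolated. So they and their eigenfunctions are analytic in $s$ \cite[Chapter VII]{Kato}.

Let $s>\frac12$ and $z=\sqrt{\zeta_k}\in(0,1)$. Differentiate the identity $q_{s,z}[\Psi]=0$ along the branch. Since $\Psi$ lies in the kernel, its variation does not contribute, and
\[
 \partial_sq_{s,z}[\Psi]=2s^2\langle a,b\rangle\,\frac{dz}{ds}.
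\]
By \eqref{ab}, $s^2z\langle a,b\rangle=\langle b,Pb\rangle>0$. Lemma~\ref{trans} now gives the stated signs.

Let $s\le\frac12$, so that $\zeta_1\le0$ and $d=1-s$. The eigenvalue equation is $A_da=\zeta_1W^{-1}a$, where
\[
 W=s^{-4}P=-s^{-4}\partial_y^2+s^{-2}+s^{-3}(1-s)S .
\]
Differentiating it in $s$ and pairing with $a$ gives
\[
 \frac{d\zeta_1}{ds}\langle a,W^{-1}a\rangle=\langle a,(\partial_sA_d)a\rangle+\zeta_1\langle W^{-1}a,(\partial_sW)W^{-1}a\rangle .
\]
Here $\partial_sA_d=2s+(2d+1)S>0$ and $\partial_sW<0$, so the right side is positive.
\end{proof}

It remains to continue the branches to the edge. We use $\kappa$ as an unknown and separate off the slowly decaying part of $f$.

\begin{lemma}\label{edge}
For each $k\ge1$ there is a function $\kappa(s)$, real analytic near $s_k$, such that $\kappa(s_k)=0$ and $\sqrt{\zeta_k}=1-\kappa(s)^2/s^2$ whenever $\kappa(s)>0$. For $k\ge2$ it satisfies $\frac{d\kappa}{ds}(s_k)>0$. For $k=1$,
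\begin{equation}\label{kap}
 \kappa(s)=\Big(1+\frac{I(s)}2\Big)(s-1)^2+O\big((s-1)^4\big),\qquad I(s)=\langle S,(-\partial_y^2+2s^2)^{-1}S\rangle .
\end{equation}
The corresponding solutions of \eqref{spec} can be chosen continuous in $s$ near $s_k$, locally uniformly in $x$.
\end{lemma}

\begin{proof}
In this proof we replace $d$ by $\delta=s-1$ in the matrix $M$. For $s<1$ this only changes the sign of $g$. Let $\iota\in\{0,1\}$ have the parity of $k-1$. Let $\mathcal X$ and $\mathcal Y$ be the spaces of functions $\phi$ of parity $(-1)^\iota$ with $\cosh(y)\phi\in H^2$ and $\cosh(y)\phi\in L^2$, respectively. We look for solutions of the form
\[
 \Psi=(\chi_\kappa+\phi,\,g)^T,\qquad \chi_\kappa=T^\iota\sech^\kappa y,\qquad \phi,g\in\mathcal X .
\]
By \eqref{ladder} and $\ell^2=2s^2-\kappa^2$, the system \eqref{fg} becomes
\begin{equation}\label{F}
 F(\kappa,\phi,g;s):=\begin{pmatrix}(-\partial_y^2+\kappa^2)\phi+\beta_\iota(\kappa)S\chi_\kappa\\(-\partial_y^2+2s^2-\kappa^2)g\end{pmatrix}-SM\Psi=0 .
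\end{equation}
For $|\kappa|<1$, of either sign, $F$ is an analytic map into $\mathcal Y^2$.

Let $\Psi_0=(f_0,g_0)^T$ span $\ker\cB(s_k,1)$. It has parity $(-1)^\iota$. By \eqref{decay} and Lemma~\ref{embedded}, $f_0(+\infty)\ne0$, so we may normalize $f_0(+\infty)=1$. Since $\sqrt2s_k>1$, \eqref{decay} shows that $f_0-\chi_0$ and $g_0$ belong to $\mathcal X$. Thus $\Psi_0$ gives a zero of $F$ at $\kappa=0$, $s=s_k$.

At this zero, the derivative of $F$ in $(\phi,g)$ is
\[
 \mathcal H=-\partial_y^2+\diag(0,2s_k^2)-SM:\ \mathcal X^2\to\mathcal Y^2 .
\]
The map $-\partial_y^2:\mathcal X\to\mathcal Y$ is injective with range $\{h:\int y^\iota h=0\}$; the inverse is $h\mapsto-\int_y^\infty(t-y)h(t)\,dt$. The map $-\partial_y^2+2s_k^2$ is an isomorphism, and multiplication by $S$ is compact. So $\mathcal H$ is Fredholm of index $-1$. It is injective by Lemma~\ref{embedded}, and its range annihilates $\Psi_0$. The range is therefore exactly $\{h:\int h\cdot\Psi_0=0\}$.

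The derivative of $F$ in $\kappa$ is the differential expression $\mathcal H$ applied to $(\xi,0)^T$, where $\xi=T^\iota\log\sech y$. Integration by parts gives
\[
 \int\partial_\kappa F\cdot\Psi_0=\big[\xi f_0'-\xi'f_0\big]_{-\infty}^{\infty}=2 .
\]
Hence the derivative of $F$ in $(\kappa,\phi,g)$ is an isomorphism. The analytic implicit function theorem provides a solution $(\kappa,\phi,g)(s)$ of \eqref{F} near $s_k$. Differentiating \eqref{F} in $s$ and pairing with $\Psi_0$, we get
\begin{equation}\label{slope}
 2\,\frac{d\kappa}{ds}(s_k)=-\partial_sq_{s,1}[\Psi_0]\Big|_{s=s_k}.
\end{equation}
For $k\ge2$ this is positive by Lemma~\ref{trans}.

If $\kappa(s)>0$, then $\Psi$ is a nonzero $L^2$ solution, so $1-\kappa^2/s^2=\sqrt{\zeta_j}$ for some $j$. For $k=1$, necessarily $j=1$. For $k\ge2$, the strict inequalities $d-1<\kappa+k-1<d$ hold at $s_k$ and persist nearby, so \eqref{encl} forces $j=k$. The last assertion of the lemma follows from the continuity of $\Psi$ in $s$, the equation \eqref{fg}, and the explicit inverse in Lemma~\ref{darboux}.

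Finally let $k=1$, so that $\iota=0$ and $\Psi_0=(1,0)^T$. Then $\kappa,\phi,g$ are all $O(\delta)$, and the first row of \eqref{F} gives $-\phi''+\kappa S=O(\delta^2)$ in $\mathcal Y$. Integrating over $\R$ shows $\kappa=O(\delta^2)$, and then $\phi=O(\delta^2)$. The second row now gives
\[
 g=\delta(-\partial_y^2+2s^2)^{-1}S+O(\delta^3).
\]
Integrate the first row once more, using $\int S=2$. The result is
\[
 2\kappa=2\delta^2+\delta\int Sg+O(\delta^4),
\]
which is \eqref{kap}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $p_k=1+2/s_k$ and $z_k=\sqrt{\zeta_k}$. The bounds \eqref{pk} and part (i) follow from Lemmas~\ref{darboux}--\ref{enclose} and~\ref{thresholds}. Together with \eqref{sign}, these lemmas also give part (v), and all of (ii) except algebraic simplicity.

For the latter, let $u$ be an eigenfunction with eigenvalue $z\ne0$. Since $z^2$ is real, we may take $u_-$ real. Suppose $(\cL_p-z)\tilde u=u$ for some $\tilde u\in H^2$. As $H$ is real and symmetric, the bilinear pairing gives
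\[
 \int u_+u_-=\int\sigma_3u\cdot u=\int u\cdot(H-z\sigma_3)\tilde u=0 .
\]
By \eqref{pm}, $\|Du_-\|^2=\langle u_-,A_su_-\rangle=s^2z\int u_+u_-=0$. Thus $A_su_-=0$, and \eqref{pm} gives $u=0$, a contradiction.

For (iv), put $\alpha^{(k)}=\kappa(s)/s$ in Lemma~\ref{edge}. If $k\ge2$, then $\kappa(s)>0$ for $s$ slightly above $s_k$. If $k=1$, then $\kappa(s)>0$ on both sides of $s=1$, because $I(s)>0$. Formula \eqref{cubic} follows from \eqref{kap}, the relations $s-1=-s(p-3)/2$ and $s=\sqrt2r$, and the evaluation \eqref{Ival} below.

Analyticity and monotonicity in (iii) are Lemma~\ref{mono}, since $ds/dp<0$. By (iv), $z_k\to1$ as $p\to p_k$. By \eqref{encl}, $\kappa>s-k-1$ for $s>1$, so $z_k=1-\kappa^2/s^2\to0$ as $p\to1$.
\end{proof}

\section{Comments on the Constants}\label{secconst}

We first evaluate $I(s)$. Let $r=s/\sqrt2$. The Fourier transform of $S$ at frequency $2t$ is $2\pi t/\sinh\pi t$. Plancherel's theorem and an integration by parts give
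\[
 I(s)=2\pi\int_0^\infty\frac{t^2\,dt}{(t^2+r^2)\sinh^2\pi t}=8r^2\int_0^\infty\frac{t\,dt}{(t^2+r^2)^2(e^{2\pi t}-1)} .
\]
Binet's second formula \cite[\S12.32]{WW}, differentiated twice, states that
\[
 \psi_1(r)=\frac1r+\frac1{2r^2}+4r\int_0^\infty\frac{t\,dt}{(t^2+r^2)^2(e^{2\pi t}-1)} .
\]
Therefore
\begin{equation}\label{Ival}
 1+\frac{I(s)}2=r\psi_1(r)-\frac1{2r}.
\end{equation}
Since $\psi_1(2^{-1/2})=2.78896\ldots$, we get $8\alpha_2=2.5299\ldots$, in agreement with the value $2.53$ computed in \cite{CG}. For $k\ge2$, \eqref{slope} shows that $4c_k$ equals the right side of \eqref{virial}, evaluated on the resonance function with $f_0(+\infty)=1$.

The enclosure \eqref{encl} is narrow enough to give useful numbers by hand. At $p_2$ it reads
\[
 d^2<2\le d^2+\frac{d^2}{(\ell+1)(\ell+2)-d^2},\qquad \ell=\sqrt2(1+d).
\]
The right side increases with $d$ and is less than $1.996$ at $d=1.381$. Hence $1.381<d<\sqrt2$, which gives
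\[
 1.828<p_2<1.84 .
\]
At $p=2$ we have $s=2$, $d=1$ and $\kappa<1$, so $\ell^2=8-\kappa^2>7$. Thus $1<\kappa(\kappa+1)<1.116$, and $0.888<z_1(2)<0.905$.

Lastly, the inequality $\kappa<d$ is the bound $z_1>(2s-1)/s^2$. It shows that $z_1>\frac12$ when $2-\sqrt2\le s\le2+\sqrt2$ and $s\ne1$. This range contains $p_2\le p<3$ and $3<p\le4$, which gives the inequalities required in \cite[Statement 1.2]{CM3}.

\end{document}
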